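# Quantum homogeneous spaces of polynomial growth

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

Compact quantum groups are the natural symmetries of noncommutative spaces. Wang [W] constructed them for finite spaces and Goswami [Go] for spectral triples, and Bhowmick's thesis [B] computes them in many cases. The homogeneous examples with symmetry of Kac type that this theory first produced belong to three families: classical homogeneous manifolds, their Rieffel deformations, and AF algebras. Goswami and Joardar [GJ] later proved that a compact connected Riemannian manifold has only classical isometries. This leaves open what happens when the manifold is itself noncommutative. Is there a homogeneous space of finite dimension whose geometry comes neither from Lie groups nor from finite dimensional algebras? We show that there is none, when the symmetry is of Kac type and dimension is measured as follows.

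Let a compact quantum group $G$ act ergodically on a unital $C^*$-algebra, and let $A$ be the algebraic sum of the spectral subspaces. We say that $A$ has **polynomial growth of degree at most $\nu$** if it is the union of subspaces $F_0\subseteq F_1\subseteq\cdots$, each a sum of spectral subspaces, such that
$$1\in F_0,\qquad F_n^*=F_n,\qquad F_mF_n\subseteq F_{m+n},\qquad \dim F_n=O(n^\nu).$$
The operator equal to $n$ on $F_n\ominus F_{n-1}$ then gives a finitely summable spectral triple, as in [OR], on which $G$ acts isometrically. For $G$ acting on itself this is polynomial growth in the sense of Banica and Vergnioux [BV], with respect to a length function. Nothing is assumed about the growth of $G$. For instance, $G$ may be a free wreath product acting on several copies of a sphere.

We call $A$ a **Lie extension** of a subalgebra $B$ if
$$B=P^K\subseteq P^H=A,$$
where $P$ is a tracial $*$-algebra with commuting trace preserving actions of $G$ and of a compact Lie group $K$, and $H\subseteq K$ is a closed subgroup acting freely on $P$. The classical model is a bundle with fibre $K/H$.

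**Theorem A.** *Let $G$ be of Kac type and let $A$ have polynomial growth of degree at most $\nu$.*

1. *If $A$ is finitely generated and infinite dimensional, it is a Lie extension of a $G$-invariant subalgebra of polynomial growth of degree at most $\nu-\frac12$.*
2. *In general, $A$ is obtained from finite dimensional $C^*$-algebras by alternately taking increasing unions and Lie extensions, with at most $2\nu$ rounds of Lie extensions.*
3. *If $A$ is infinite dimensional and has no invariant unital $*$-subalgebra other than $\mathbb C$ and $A$, then $A=P^H$, where a compact Lie group $K\supseteq H$ acts ergodically on $P$ and commutes with $G$.*

The main intermediate result says that such a space has a cotangent bundle with a classical structure group.

**Theorem B.** *In the situation of Theorem A(1), there is a nonzero equivariant bimodule $\Omega$, projective of rank $d\le36\nu$ on both sides, which is universal for equivariant derivations into finite bimodules modulo inner derivations. The tensor category generated by $\Omega$ is the representation category of a closed subgroup of $O(d)$.*

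Theorem A is a noncommutative counterpart of Gromov's theorem [Gr] and of its versions for homogeneous spaces, due to Trofimov [Tr] and Losert [L]. Growth of quantum groups is studied in [BV] and [DPR], and the latter paper also considers ergodic actions. Growth is used to control the modular group of an ergodic action in [HLS] and [P]. These papers contain no structure theorem of this kind.

The paper is arranged as follows. Section 1 fixes notation. Section 2 constructs $\Omega$ by adapting Ozawa's entropy proof of Gromov's theorem [Oz], which builds on work of Shalom [S] and Kleiner [K]. Section 3 equips $\Omega$ with a braiding. For a group this braiding is just the flip. In general, proving that it is a symmetry is the main difficulty, and this is done in Section 4 by a central limit theorem. Section 5 lifts derivations to the resulting frame bundle. Section 6 produces $K$ and proves Theorem A.

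## 1. Preliminaries

### 1.1 Ergodic actions

**Assumption.** Until the end of Section 6, $A$ is as in Theorem A(1).

The spectral subspaces of an ergodic action are finite dimensional [Bo]. For a compact group, the multiplicity of a representation is at most its dimension [HLS]. Let $\tau$ be the invariant state, $\langle a,b\rangle=\tau(a^*b)$ and $m_n=\dim F_n$. Norms of vectors are Hilbert space norms, and $c,C$ denote constants. Every equivariant operator on $A$ preserves each $F_n$.

A finite family $(\xi_i)$ is **covariant** if it is the image of an orthonormal basis of a unitary representation under an equivariant map. As $G$ is of Kac type, both $\sum\xi_i\otimes\bar\xi_i$ and $\sum\bar\xi_i\otimes\xi_i$ are then invariant. In particular, $\sum a_i^*a_i$ and $\sum a_ia_i^*$ are scalars for a covariant family in $A$.

**Lemma 1.1** (compare [HLS], [P]). *The state $\tau$ is a trace.*

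*Proof.* The formula $\tau(ab)=\tau(b\,\varsigma(a))$ defines an equivariant automorphism $\varsigma$, positive on each spectral subspace, with $\varsigma(a^*)=\varsigma^{-1}(a)^*$. Let $W\subseteq F_c$ be an eigenspace, with eigenvalue $\lambda$. An orthonormal basis of $W$ satisfies $\sum w^*w=\dim W$, so $W^n\ne0$. The same identity for $W^n$ shows that a unit vector $b\in W^n$ satisfies $\lambda^n=\tau(bb^*)\le\dim W^n\le m_{cn}$. Hence $\lambda\le1$, and likewise $\lambda^{-1}\le1$. ∎

### 1.2 Equivariant bimodules

A **bimodule** is an algebraic $G$-comodule with an invariant inner product and commuting equivariant left and right $*$-representations of $A$. We also use Hilbert space completions, applying formulas to their $G$-finite vectors. There are $A$-valued inner products, defined by
$$\tau(\langle\xi,\eta\rangle_A\,a)=\langle\xi,\eta a\rangle,\qquad\tau(a\,{}_A\langle\xi,\eta\rangle)=\langle\eta,a\xi\rangle .$$
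By ergodicity, a covariant family satisfies
$$\sum\langle\xi_i,\xi_i\rangle_A=\sum{}_A\langle\xi_i,\xi_i\rangle=\sum\|\xi_i\|^2.\tag{1.1}$$

A finitely generated equivariant right submodule is projective and orthogonally complemented, and its equivariant endomorphisms form a finite dimensional $C^*$-algebra [DY]. It has a covariant **right frame**, that is, a family with $\xi=\sum\xi_i\langle\xi_i,\xi\rangle_A$. The vectors $\xi_ia$, with $a$ in an orthonormal basis of $A$, then form a Parseval frame.

Put $\theta_\xi=\xi\langle\xi,\cdot\rangle_A$. Right linear operators carry the trace with $\operatorname{Tr}_A\theta_\xi=\|\xi\|^2$, and the right rank is $d_R=\operatorname{Tr}_A1$. Left frames and the left rank $d_L$ are defined in the same way.

A bimodule is **finite** if it is finitely generated on both sides. **Morphisms** are equivariant bimodule maps, and tensor products of bimodules are over $A$. Finite bimodules form a rigid $C^*$-tensor category with simple unit, the evaluation maps being the two inner products.

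### 1.3 Random walks and harmonic derivations

A **step** is a covariant family $(v_i)$ of self-adjoint generators of $A$ with $\sum v_i^2=1$, one of which is a scalar $\ge\frac12$. Put $\Phi(\xi)=\sum v_i\xi v_i$. On the invariant vectors of a bimodule, $\Phi$ is self-adjoint with spectrum in $[-\frac12,1]$, and its fixed vectors are the central ones. The **central part** of an invariant vector is its projection onto these.

All derivations are equivariant. A derivation $\delta$ is **harmonic** if $\sum\delta(v_i)v_i=0$, or equivalently $\sum v_i\delta(v_i)=0$. For any $\delta$, the vector $\sum\delta(v_i)v_i$ has zero central part, and for $\delta=[\eta,\cdot]$ it equals $(1-\Phi)\eta$. Hence a derivation into a finite bimodule is uniquely the sum of a harmonic and an inner one.

We call $\delta$ **real** if the bimodule has an antiunitary involution $J$, compatible with $G$, such that $J(a\xi b)=b^*J(\xi)a^*$ and $J\delta(a)=\delta(a^*)$. The direct sum of any derivation and its conjugate is real. For real $\delta$ one has
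$$\delta^*(\omega a)=\delta^*(\omega)a-\langle J\omega,\delta a\rangle_A.\tag{1.2}$$

Sums over $w$ below run over all words of length $n$ in the $v_i$. Let $\rho_n=\sum_w|w\rangle\langle w|$, an equivariant density matrix on $L^2(A)$.

**Lemma 1.2.** *There are numbers $\varepsilon_n\ge0$ with $\liminf n\varepsilon_n\le\nu$ such that $\sum_i\|[v_i,\rho_n^{1/2}]\|_{HS}^2\le9\varepsilon_n$. If $\delta:A\to E$ is harmonic and $T:A\to E$ is equivariant, then*
$$\Big|\sum_{i,w}\langle\delta(v_i)w,T(v_iw)\rangle\Big|\le3\sqrt{\varepsilon_n}\,\Big[\Big(\sum_{i,w}\|\langle\delta v_i,Tw\rangle_A\|^2\Big)^{1/2}+\Big(\sum_{i,w}\|T^*(\delta(v_i)w)\|^2\Big)^{1/2}\Big].\tag{1.3}$$

*Proof.* Let $\varepsilon_n$ be the entropy of $\rho_{n+1}$ minus that of $\rho_n$. Since $\rho_n$ has rank at most $m_{cn}$, we have $\liminf n\varepsilon_n\le\nu$.

Take eigenbases $e_\alpha$ of $\rho_n$ and $f_\beta$ of $\rho_{n+1}$, with eigenvalues $p_\alpha$ and $q_\beta$. The matrix $c_{\alpha\beta}=\sum_i|\langle f_\beta,v_ie_\alpha\rangle|^2$ is doubly stochastic and carries $p$ to $q$. The inequality $(\sqrt p-\sqrt q)^2\le p\log(p/q)-p+q$ therefore gives
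$$\sum_i\|v_i\rho_n^{1/2}-\rho_{n+1}^{1/2}v_i\|_{HS}^2\le\varepsilon_n.$$
The scalar member of the step gives $\|\rho_n^{1/2}-\rho_{n+1}^{1/2}\|_{HS}^2\le4\varepsilon_n$, and the first assertion follows.

Put $Z_i=\langle\delta v_i,T(\cdot)\rangle_A$. By harmonicity the left side of (1.3) equals $|\sum_i\operatorname{Tr}(Z_i[v_i,\rho_n])|$. Write $[v,\rho]=[v,\rho^{1/2}]\rho^{1/2}+\rho^{1/2}[v,\rho^{1/2}]$ and apply the Cauchy–Schwarz inequality. ∎

## 2. Definition and existence of the cotangent bimodule

Let $\delta$ be a real derivation whose range generates a Hilbert bimodule $\mathcal H$. Let $\mathcal H_0$ be the span of $\delta(A)A$.

**Lemma 2.1.** *For $\xi,\eta\in\mathcal H_0$ there is $c$ such that $\langle\xi,F_n\eta\rangle_A$ and ${}_A\langle\xi F_n,\eta\rangle$ lie in $F_{n+c}$ for all $n$.*

*Proof.* The operator $\Delta=\delta^*\delta$ is equivariant. Reality and traciality give
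$$2\langle\delta a,\delta b\rangle_A=\Delta(a^*)b+a^*\Delta(b)-\Delta(a^*b).$$
Hence $\langle\delta F_m,\delta F_n\rangle_A\subseteq F_{m+n}$. The first assertion follows from $a\,\delta b=\delta(ab)-\delta(a)b$, and the second by applying $J$. ∎

**Lemma 2.2.** *Every closed invariant sub-bimodule $E\subseteq\mathcal H$ has $d_L(E)=d_R(E)$. If this number $d(E)$ is finite, every nonzero equivariant right submodule of $E$ has rank at least $1/d(E)$, and the $G$-finite vectors of $E$ form a finite bimodule.*

*Proof.* Suppose $d_R(E)<\infty$, and let $(\xi_k)$ be a possibly infinite right frame of $E$. Let $\eta_1,\dots,\eta_N$ be a covariant left frame of a left submodule of rank $l$. With $a$ running over an orthonormal basis of $F_n$,
$$m_nl=\sum_{a,j,k}\|\langle\xi_k,a\eta_j\rangle_A\|^2.$$
By (1.1), for any vector $\xi$ and any covariant family $(\eta'_j)$ of size $N$,
$$\sum_{a,j}\|\langle\xi,a\eta'_j\rangle_A\|^2\le Nm_n\|\xi\|^2\sum_j\|\eta'_j\|^2.$$
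So, with an error $\varepsilon m_n$, we may keep finitely many $k$ and approximate the $\xi_k$ and $(\eta_j)$ within $\mathcal H_0$. By Lemma 2.1, all but $\varepsilon m_n$ of the sum comes from components in $F_{n+c}$, where $c$ depends only on $\varepsilon$. Let $b$ run over an orthonormal basis of $F_{n+c}$. Bessel's inequality for the vectors $a\eta_j$ gives
$$(l-\varepsilon)m_n\le\sum|\langle\xi_kb,a\eta_j\rangle|^2\le\sum\|\xi_kb\|^2=m_{n+c}\,d_R(E).$$
As $\liminf m_{n+c}/m_n=1$, we get $d_L\le d_R$. The reverse inequality is symmetric.

The second assertion is a form of the Pimsner–Popa inequality [PP]. Let $(\xi_i)$ be a covariant right frame of a submodule of rank $d'$. Expand $\xi_j=\sum_ka_{jk}\eta_k$ in a left frame of $E$. Then $\sum_{j,k}a_{jk}a_{jk}^*=d'$, and Cauchy–Schwarz gives
$$d'=\sum_{i,j}\|\langle\xi_i,\xi_j\rangle_A\|^2\le d(E)\sum_{i,j,k}\|a_{jk}^*\xi_i\|^2=d(E)\,d'^2.$$
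Thus $E$ contains at most $d(E)^2$ mutually orthogonal submodules on either side, so it is finitely generated on both sides. ∎

**Proposition 2.3.** *There is a nonzero finite bimodule $\Omega$ of rank $d\le36\nu$, with a real harmonic derivation $\partial:A\to\Omega$, such that every derivation into a finite bimodule equals $S\partial$ plus an inner derivation, for a unique morphism $S$.*

*Proof.* Let $\delta$ be as above and harmonic, and put $\Theta=\sum\theta_{\delta v_i}$. Harmonicity gives $\sum_w\delta(w)w^*=0$, and hence $\sum_w\theta_{\delta w}=\sum_{j<n}\Phi^j(\Theta)$. By the mean ergodic theorem in $L^2(\operatorname{Tr}_A)$, the operators $n^{-1}\sum_w\theta_{\delta w}$ converge to a positive bimodule map $\kappa$, the central part of $\Theta$. We call $\kappa$ the **covariance**.

Apply (1.3) with $T=\delta$, using (1.2) for the last term. This gives
$$\operatorname{Tr}_A\Theta\le6\sqrt\nu\,(\operatorname{Tr}_A\kappa^2)^{1/2}.\tag{2.1}$$
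If $\delta\ne0$, a spectral projection of $\kappa$ therefore cuts out a nonzero sub-bimodule of finite rank. Applying this to orthogonal complements, we see that the $J$-stable sub-bimodules $E$ of finite rank have dense union.

On such an $E$ the left and right traces of morphisms agree, by Lemma 2.2. So $\kappa|_E$ commutes with $J$. It is invertible because $\delta$ generates. Apply (2.1) to $\kappa^{-1/2}$ times the component of $\delta$ in $E$, which has covariance $1$. We obtain $d(E)\le36\nu$, and hence $d(\mathcal H)\le36\nu$.

Irreducible summands have rank at least $1$. So we can choose a generating real harmonic derivation $\partial:A\to\Omega$ with the largest possible number of summands. If $\delta$ is any harmonic derivation, the bimodule generated by $\partial\oplus\delta\oplus\bar\delta$ projects isomorphically onto $\Omega$. Thus $\delta=S\partial$, which gives the universal property.

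It remains to show that $\Omega\ne0$. Let $A$ act on both sides of the Hilbert–Schmidt operators on $L^2(A)$ through left multiplication. A nonzero central invariant vector would give a nonzero finite dimensional invariant left ideal of $A$. Such an ideal contains $1$, which is impossible. By Lemma 1.2, the spectrum of $\Phi$ on invariant vectors therefore accumulates at $1$.

Choose invariant unit vectors $\zeta_k$ with spectral support in $[1-2t_k,1-t_k]$, where $t_k\to0$. The derivations $\delta_k=t_k^{-1/2}[\zeta_k,\cdot]$ satisfy $2\le\sum\|\delta_kv_i\|^2\le4$ and $\sum\delta_k(v_i)v_i\to0$. Their ultralimit is nonzero and harmonic. ∎

**Notation.** Let $\mathcal C$ be the full tensor subcategory generated by $\Omega$, and write $\Omega^m=\Omega^{\otimes m}$. The morphism $g(\omega\otimes\eta)=\langle J\omega,\eta\rangle_A$ makes $\Omega$ self-dual. By Lemma 2.2 it is a standard solution of the conjugate equations. Thus $\operatorname{Tr}_A$ restricts to the spherical trace $\operatorname{tr}$ of $\mathcal C$, whose Hilbert norm we denote by $\|\cdot\|_2$.

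## 3. Connections and braidings

### 3.1 The half-braiding of a universal derivation

We use bimodule connections in the sense of [DM].

**Lemma 3.1.** *For $E\in\mathcal C$ there are an equivariant map $\nabla_E:E\to\Omega\otimes E$ and a unique morphism $\psi_E:E\otimes\Omega\to\Omega\otimes E$ such that*
$$\nabla_E(a\xi)=a\nabla_E\xi+\partial a\otimes\xi,\qquad\nabla_E(\xi a)=(\nabla_E\xi)a+\psi_E(\xi\otimes\partial a).$$
*The $\psi_E$ form a half-braiding: they are invertible, natural in $E$, and satisfy $\psi_{E\otimes F}=(\psi_E\otimes1)(1\otimes\psi_F)$. For morphisms $S$, the following hold up to adding morphisms:*
$$\nabla S=(1\otimes S)\nabla,\qquad\nabla_{E\otimes F}=\nabla_E\otimes1+(\psi_E\otimes1)(1\otimes\nabla_F),\qquad\nabla_E^*=-(g\otimes1)\nabla_{\Omega\otimes E}.$$
*Finally, $\psi=\psi_\Omega$ satisfies*
$$g\psi=g,\qquad(1\otimes g)(\psi\otimes1)=(g\otimes1)(1\otimes\psi^{-1}),\qquad(1\otimes g)(\psi^*\otimes1)=(g\otimes1)(1\otimes\psi).\tag{3.1}$$

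*Proof.* A covariant left frame gives a map $\nabla$ satisfying the left Leibniz rule. Sending $a$ to the map $\xi\mapsto\nabla(\xi a)-(\nabla\xi)a$ defines a derivation into the left linear maps from $E$ to $\Omega\otimes E$, that is, into $\bar E\otimes\Omega\otimes E$. Apply Proposition 2.3 and absorb the inner part into $\nabla$. This gives $\nabla_E$ and $\psi_E$. We take $\nabla_A=\partial$.

Now suppose that an equivariant map $T:E\to F$ satisfies
$$T(a\xi)=aT\xi+S_L(\partial a\otimes\xi),\qquad T(\xi a)=(T\xi)a+S_R(\xi\otimes\partial a)$$
for morphisms $S_L,S_R$. Then $T-S_L\nabla_E$ is left linear, and it exhibits the derivation defined by $S_R-S_L\psi_E$ as inner. By Proposition 2.3, $S_R=S_L\psi_E$ and $T-S_L\nabla_E$ is a morphism.

Apply this to $\nabla S$ and to the tensor product connection. We obtain uniqueness, naturality, multiplicativity and the first two rules. Naturality with respect to the duality maps gives invertibility and the middle identity in (3.1). For $T=\nabla_E^*$ one computes $S_L=-g\otimes1$ and $S_R=-(1\otimes g)(\psi_E^*\otimes1)$. This gives the third rule. The cases $E=A$ and $E=\Omega$ give the remaining identities. ∎

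The lemma applies to every real derivation with the universal property. Adding $[\eta,\cdot]$ to $\partial$ does not change $\psi_E$, since one can add $\eta\otimes\xi-\psi_E(\xi\otimes\eta)$ to $\nabla_E\xi$. Replacing $\partial$ by $S\partial$, with $S$ invertible and commuting with $J$, replaces $\psi_E$ by $(S\otimes1)\psi_E(1\otimes S^{-1})$. We shall use such changes to make $\psi$ nearly unitary.

### 3.2 A Følner property

Define $Q_n\in\operatorname{End}(\Omega)$ by $\operatorname{tr}(Q_nS)=\sum_a\langle\partial a,S\partial a\rangle$, where $a$ runs over an orthonormal basis of $F_n$. The $Q_n$ increase, commute with $J$, and are invertible for large $n$.

**Lemma 3.2.** *For each $c\ge1$ there is a sequence of $n\to\infty$ along which $m_{n+c}/m_n\to1$ and $Q_n^{-1/2}Q_{n+c}Q_n^{-1/2}\to1$.*

*Proof.* Suppose not. Then $m_{n+c}\det Q_{n+c}\ge(1+\varepsilon)m_n\det Q_n$ for all large $n$, with determinants taken in a faithful representation of $\operatorname{End}(\Omega)$.

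For large $j$ put $n_j=cj^3$, $\delta_j=Q_{n_j}^{-1/2}\partial$ and $\Delta_j=\delta_j^*\delta_j$. Then $\Delta_{j+1}\le\Delta_j$, and $\Delta_j$ has trace $d$ on $F_{n_j}$. Its trace on $F_{n_{j+1}}$ is $\operatorname{tr}(Q_{n_j}^{-1}Q_{n_{j+1}})$. Since $m_n$ grows polynomially, $\Delta_j$ has an eigenspace $W\subseteq F_{n_{j+1}}$ with eigenvalue $s^2\ge e^{\varepsilon'j^2}$.

Put $r_j=20^j\sqrt d$. Let $\mathcal X_j$ be the part of $F_{n_1+\dots+n_j}$ on which $\Delta_j\le r_j^2$, and let $\Pi$ be its projection. Let $w$ and $a$ run over orthonormal bases of $W$ and $\mathcal X_j$, and set
$$\Pi'=\frac1{\dim W}\sum_{w,a}|wa\rangle\langle wa|.$$
Then $0\le\Pi'\le1$ and $\operatorname{Tr}\Pi'=\dim\mathcal X_j$.

On $A\oplus\Omega$ let $\mathcal D(b,\omega)=(\delta_j^*\omega,\delta_jb)$. The vector $\hat w=(w,\delta_jw/s)$ is an eigenvector with eigenvalue $s$. By (1.1) and (1.2), the mean over $w$ of $\|(\mathcal D-s)(\hat wa)\|^2$ is at most $(1+d)r_j^2$. Hence, for large $j$,
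$$\operatorname{Tr}(\Pi\Pi')\le\frac{(1+d)r_j^2}{(s-r_j)^2}\dim\mathcal X_j\le0.1\dim\mathcal X_j.$$
It follows that $\operatorname{Tr}(\Pi+\Pi')^2\le2.2\dim\mathcal X_j$.

By the Leibniz rule, $\operatorname{Tr}((\Pi+\Pi')\Delta_{j+1})\le2(r_j+\sqrt d)^2\dim\mathcal X_j$. So the compression of $\Pi+\Pi'$ to $\mathcal X_{j+1}$ has trace at least $1.98\dim\mathcal X_j$. Cauchy–Schwarz now gives $\dim\mathcal X_{j+1}\ge\frac32\dim\mathcal X_j$. This is impossible, because $1\in\mathcal X_j\subseteq F_{cj^4}$. ∎

### 3.3 A unitary limit

**Proposition 3.3.** *There is a sequence of steps, each with a real harmonic derivation of the form $S\partial+(\text{inner})$ with $S$ invertible, such that the covariances tend to $1$ and the half-braidings tend to a unitary half-braiding $(\sigma_E)$ on $\Omega$.*

*Proof.* Fix a large $c$ and let $n$ run through the sequence of Lemma 3.2. Let $\Pi_n$ be the projection onto $F_n$, and let $a$ run over a self-adjoint orthonormal basis of $F_n$. Put $\Pi'_n=\sum v_i\Pi_nv_i$, so that $\Pi'_n\le\Pi_{n+c}$.

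By harmonicity, this inequality gives $Q_n+m_n\kappa\le Q_{n+c}$, where $\kappa$ is the invertible covariance of $\partial$. Hence $S_n=(Q_n/m_n)^{-1/2}$ tends to $0$. Put $\partial_n=S_n\partial$, with connection $(S_n\otimes1)\nabla$ and half-braiding $\psi^{(n)}$.

For a positive equivariant operator $\Pi=\sum|b\rangle\langle b|$ of finite rank, define
$$\Theta(\Pi)=m_n^{-1}\sum\theta_{\partial_nb},\qquad e(\Pi)=m_n^{-1}\sum\partial_n(b)b^*.$$
Both are additive in $\Pi$, and $\|e(\Pi)\|^2\le m_n^{-1}\operatorname{Tr}\Pi\cdot\operatorname{Tr}_A\Theta(\Pi)$. The Leibniz rule gives
$$\Theta(\Pi_n')=\Phi\,\Theta(\Pi_n)+o(1),\qquad e(\Pi_n')=\Phi\,e(\Pi_n).$$
By Lemma 3.2, $\Theta$ and $e$ tend to $0$ on both $\Pi_{n+c}-\Pi_n$ and $\Pi_{n+c}-\Pi_n'$. So $\Theta(\Pi_n)$ and $e(\Pi_n)$ are asymptotically fixed by $\Phi$. They lie in fixed finite dimensional spaces and have central parts $1$ and $0$. Therefore
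$$\Theta(\Pi_n)\to1,\qquad e(\Pi_n)\to0.\tag{3.2}$$

Take the step consisting of the $a/\sqrt{2m_n}$ and the $v_i/\sqrt2$. Its Markov operator has a spectral gap on the invariant vectors of $\Omega$, uniformly in $n$. By (3.2), the inner correction which makes $\sqrt2\,\partial_n$ harmonic for this step tends to $0$, and the covariance tends to $1$.

Let $(\xi'_i)$ be a right frame and $(\xi_j)$ a left frame of $\Omega$. Write $\xi'_ia=\sum_ja_{ij}\xi_j$, where $a_{ij}={}_A\langle\xi'_ia,\xi_j\rangle$ lies in $F_{n+c}$ by Lemma 2.1. Since $\langle b,a_{ij}\rangle=\langle b\xi_j,\xi'_ia\rangle$, Bessel's inequality gives $\sum_{a,i,j}|a_{ij}\rangle\langle a_{ij}|\le d\,\Pi_{n+c}$. Applying the connection to $\xi'_ia$ gives, uniformly in $a$,
$$\psi^{(n)}(\xi'_i\otimes\partial_na)=\sum_j\partial_na_{ij}\otimes\xi_j+o(1).$$
Take squared norms, sum over $i$ and $a$, and divide by $m_n$. By (3.2) the left side is at least $(1-o(1))\|\psi^{(n)}\|_2^2$. The right side is at most $d\operatorname{Tr}_A\Theta(\Pi_{n+c})+o(1)=d^2+o(1)$.

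By (3.1) the inverse of $\psi^{(n)}$ is a rotation of it, so it has the same $2$-norm. Thus $h=\psi^{(n)*}\psi^{(n)}$ satisfies $\operatorname{tr}(h+h^{-1}-2)\to0$. A subsequence of the $\psi^{(n)}$ therefore converges to a unitary $\sigma$. The other $\psi^{(n)}_E$ converge by naturality and multiplicativity. ∎

## 4. Symmetry of the braiding

The unitary $\sigma=\sigma_\Omega$ satisfies (3.1) and the braid relation. Together with the conjugate equations for $g$, these are the defining relations of unoriented tangles [FY]. So every tangle defines a morphism, which depends only on its isotopy class. We draw $\sigma$ with the right input passing over the left one.

### 4.1 A braided Gaussian process

The following construction is a time-ordered Fock space. Related processes and Wick formulas appear in [BLW], [F] and [Oe]. For $E\in\mathcal C$ put
$$\mathcal F_E=\bigoplus_{k\ge0}L^2\big(\{0<t_1<\dots<t_k<1\},\operatorname{Hom}(\Omega^k,E)\big),$$
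with vacuum $\mathbf1\in\mathcal F_A$. Morphisms act by composition on the left.

Let $\beta_j$ be the braid which pulls the $j$-th strand to the far left, over the preceding strands. Let $g_j^*$ insert a cup at positions $j,j+1$. For an interval $I$, define $\mathsf L_I=\mathsf L_I^++\mathsf L_I^-:\mathcal F_E\to\mathcal F_{\Omega\otimes E}$ on vectors with finitely many levels by
$$(\mathsf L_I^+f)(t_1,\dots,t_{k+1})=\sum_j1_I(t_j)\,\big(1\otimes f(t_1,\dots,\widehat{t_j},\dots,t_{k+1})\big)\beta_j,$$
$$(\mathsf L_I^-f)(t_1,\dots,t_{k-1})=\sum_j\int_{I\cap(t_{j-1},t_j)}\big(1\otimes f(\dots,t_{j-1},s,t_j,\dots)\big)\beta_jg_j^*\,ds.$$
In the second formula $t_0=0$ and $t_k=1$. Define $\mathsf R_I:\mathcal F_E\to\mathcal F_{E\otimes\Omega}$ in the same way, pulling the strand to the far right, under the following strands. We omit $I$ when $I=[0,1]$.

By Cauchy–Schwarz, these operators have norm $O(\sqrt m)$ on levels at most $m$. The tangle relations give $\mathsf R_I^*=(1\otimes g)\mathsf R_I$ and
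$$\mathsf L_IS=(1\otimes S)\mathsf L_I,\qquad\mathsf L_I^*=(g\otimes1)\mathsf L_I.\tag{4.1}$$

Induction on $m$ gives the following **Wick formula** for the value of $\mathsf L_{I_1}\cdots\mathsf L_{I_m}\mathbf1$ at $(t_1,\dots,t_k)$.

- Join the $k$ inputs to $k$ of the $m$ outputs and pair the other outputs, in all possible ways.
- Give the $j$-th input strand the time $t_j$, and integrate over a time for each pair. A strand ending at the $i$-th output must have its time in $I_i$.
- Form the tangle in which later strands lie above earlier ones.

In this description $\mathsf R_I$ appends an output on the right.

Write $\operatorname{Sh}_{j,l}$ for the sum of the positive braids of all $(j,l)$-shuffles. The level zero components $M_m$ of $\mathsf L^m\mathbf1$ are invariant under rotation of the outputs, by the Wick formula. Singling out the earliest pair gives
$$M_0=1,\qquad M_1=0,\qquad M_2=g^*,\qquad M_m=\tfrac2m\operatorname{Sh}_{2,m-2}(M_2\otimes M_{m-2}).\tag{4.2}$$

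A **polynomial** from $E'$ to $E$ is a formal sum $p=\sum p_m\mathsf L^m$ with $p_m\in\operatorname{Hom}(\Omega^m\otimes E',E)$. Products and adjoints are formed by the rules (4.1). For $E=E'$ put $\mu(p)=\sum\operatorname{tr}(p_m(M_m\otimes1))$.

For $E'=A$ we identify $p$ with the vector $p\mathbf1\in\mathcal F_E$, whose kernels are polynomial in the times. Rotation invariance of the $M_m$ gives
$$\|p\|^2=\mu(p^*p)=\mu(pp^*).\tag{4.3}$$
Let $\varphi(p)$ be the value at $t_1=0$ of the level one kernel:
$$\varphi(p)=\sum_mp_m\operatorname{Sh}_{1,m-1}(1\otimes M_{m-1})\in\operatorname{Hom}(\Omega,E).$$

### 4.2 The central limit theorem

The next result says that this process has finite Fisher information.

**Proposition 4.1.** *There is $C$ such that $\|\varphi(p)\|_2\le C\|p\|$ for all $E$ and all polynomials $p\in\mathcal F_E$.*

*Proof.* It suffices to prove $|\operatorname{tr}\varphi(p)|\le C\|p\|$ for $E=\Omega$, since this can be applied to $\varphi(p)^*p$.

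Fix one step $(v_i)$ from Proposition 3.3, with its derivation $\partial$, covariance $\kappa$ and half-braiding $\psi$. Put $x=\sqrt{-1}\,\nabla$. By Lemma 3.1,
$$x^m(ab)=a\,x^m(b)+\sum_{j\ge1,\ j+l\le m}C_{j,l}\big(x^j(a)\otimes x^l(b)\big).\tag{4.4}$$
Here the $C_{j,l}$ are morphisms, and $C_{j,m-j}$ is the shuffle sum formed with $\psi$.

Let $Y_m(n)=\sum_wx^m(w)w^*$, an invariant vector of $\Omega^m$. Then $Y_0=1$ and $Y_1=0$. Applying $x^2$ to $\sum v_i^2=1$ shows that the central part of $Y_2(1)$ is $M'_2=\frac12(1+\psi)(\kappa\otimes1)g^*$. Define $M'_m$ from $M'_2$ and $\psi$ by the recursion (4.2). We claim that
$$Y_m(n)=n^{m/2}M'_m+O(n^{(m-1)/2}),\tag{4.5}$$
and that the noncentral part of $Y_m(n)$ is $O(n^{(m-2)/2})$.

By (4.4),
$$Y_m(n+1)=\Phi Y_m(n)+\sum_{j\ge1,\,l}C_{j,l}\Big(\sum_ix^j(v_i)\otimes Y_l(n)v_i\Big).$$
Harmonicity kills the central part of $Y_l$ in the terms with $j=1$. By induction on $m$, the sum is therefore
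$$n^{(m-2)/2}\,C_{2,m-2}\big(Y_2(1)\otimes M'_{m-2}\big)+O(n^{(m-3)/2}).$$
Since $\Phi$ fixes central vectors and strictly contracts their complement, the claim follows.

Now apply (1.3) to $T_n=\sum n^{-m/2}p_mx^m$. By (4.4), (4.5) and harmonicity, $\sqrt n$ times the left side tends to $|\operatorname{tr}(\kappa\varphi'(p))|$, where $\varphi'$ is formed with $\psi$ and $M'$.

By Lemma 3.1, $x$ obeys the rules (4.1) up to morphisms. So $T_n^*T_n$ and $T_nT_n^*$ arise from $p^*p$ and $pp^*$ by substituting $x/\sqrt n$ for $\mathsf L$, up to terms with an extra factor $n^{-1/2}$. For $\omega\in E'$ and a morphism $q:\Omega^m\otimes E'\to E'$, the Leibniz rule and (4.5) give
$$n^{-m/2}\sum_w\langle\omega w,q\,x^m(\omega w)\rangle\longrightarrow\langle\omega,q\,\psi_{E'}^{[m]}(\omega\otimes M'_m)\rangle,$$
where $\psi^{[m]}_{E'}$ moves $m$ strands over $E'$. With $E'=\Omega$ this computes the limit of the last sum in (1.3). By Lemma 2.2 the other sum is at most $d\operatorname{tr}(\kappa)\sum_w\|T_nw\|^2$, whose limit is computed with $E'=A$.

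We obtain an inequality whose terms depend continuously on $\psi$ and $\kappa$. Its constant $3\sqrt\nu$ does not depend on the step. Let $\kappa\to1$ and $\psi\to\sigma$. Then $M'_m\to M_m$, and the tangle $M_m$ slides over any strand. Thus
$$|\operatorname{tr}\varphi(p)|\le3\sqrt\nu\,\big(d\,\mu(p^*p)^{1/2}+\mu(pp^*)^{1/2}\big),$$
and (4.3) completes the proof. ∎

### 4.3 Identification of the structure group

**Proposition 4.2.** *One has $\sigma^2=1$.*

*Proof.* The map $\varphi$ extends to the closure of the polynomials in $\mathcal F_\Omega$. Choose $\xi$ in this closure with $\langle\xi,p\rangle=\operatorname{tr}\varphi(p)$, and put $k=\varphi(\xi)$. If $Sk=0$ for some $S\in\operatorname{End}(\Omega)$, then $\|S\xi\|^2=\operatorname{tr}(S^*Sk)=0$, and so $\operatorname{tr}(S^*S)=\langle S\xi,S\mathsf L\mathbf1\rangle=0$. Hence $k$ is invertible.

Consider the braided commutator $\mathsf C=\mathsf L-\sigma\mathsf R:\mathcal F_\Omega\to\mathcal F_{\Omega^2}$. Both $\mathsf C$ and $\mathsf C^*$ preserve polynomials and raise the degree by at most one.

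Let $U_\varepsilon$ be the isometry which rescales time from $[0,1]$ to $[0,\varepsilon]$. On vectors of $\mathcal F_E$ supported in times at most $\varepsilon$, we have $\mathsf L_{(\varepsilon,1]}=\sigma_E\mathsf R_{(\varepsilon,1]}$. By (3.1), the later times then cancel in both $\mathsf C$ and $\mathsf C^*$. Therefore
$$\mathsf CU_\varepsilon=\sqrt\varepsilon\,U_\varepsilon\mathsf C,\qquad\mathsf C^*U_\varepsilon=\sqrt\varepsilon\,U_\varepsilon\mathsf C^*.\tag{4.6}$$

**Step 1.** *$\langle\xi,\mathsf C^*\eta\rangle=0$ for every $\eta\in\mathcal F_{\Omega^2}$ with finitely many levels.*

First let $\eta$ be a polynomial. By (4.6),
$$\operatorname{tr}\varphi(\mathsf C^*\eta)=\lim_{\varepsilon\to0}\varepsilon^{-1/2}\langle U_\varepsilon\mathsf L\mathbf1,\mathsf C^*\eta\rangle=\lim_{\varepsilon\to0}\langle U_\varepsilon(1-\sigma)\mathsf L^2\mathbf1,\eta\rangle.$$
The limit is zero, because the level zero component $(1-\sigma)g^*$ vanishes.

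Let $\xi_m$ be the projection of $\xi$ onto polynomials of degree at most $m$. By what we just proved, $\mathsf C\xi_m$ is orthogonal to polynomials of degree at most $m-1$. Hence
$$\|\mathsf C\xi_m\|\le\|\mathsf C(\xi_m-\xi_{m-2})\|\le C\sqrt m\,\|\xi_m-\xi_{m-2}\|.$$
Since $\sum\|\xi_m-\xi_{m-2}\|^2<\infty$, the right side tends to $0$ along a subsequence. This proves Step 1.

**Step 2.** *If $q\in\mathcal F_\Omega$ has no level zero component, then $\varepsilon^{-1/2}\langle\xi,U_\varepsilon q\rangle\to\langle k\mathsf L\mathbf1,q\rangle$.*

With a polynomial $p$ in place of $\xi$ and $\varphi(p)$ in place of $k$, this follows from continuity of the kernels. So it suffices to prove, for $\varepsilon\le\frac12$, the uniform bound
$$|\langle p,U_\varepsilon q\rangle|\le C\sqrt\varepsilon\,\|p\|\,\|q\|.$$

Fix $s\le\frac12$ and $t=(t_1,\dots,t_l)$ with all $t_i<s$. Regard $p(t,t')$ as a function of further times $t'$ in $(s,1)$, and bend the first $l$ inputs into outputs. In the Wick formula, strands with times below $s$ lie under all the others. So this function is a polynomial $p_t$ in $\mathsf L_{[s,1]}$, with values in $\Omega^{l+1}$. Moreover $\sum_l\int\|p_t\|^2dt=\|p\|^2$.

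Proposition 4.1, rescaled to $[s,1]$, gives $\|p(t,s)\|_2\le C(1-s)^{-1/2}\|p_t\|$. Square this, integrate over $t$ and over $s\le\varepsilon$, and sum over $l$. The part of $p$ of positive level supported in times at most $\varepsilon$ thus has squared norm at most $C\varepsilon\|p\|^2$, as required.

**Step 3.** Let $\eta=S\mathsf L^2\mathbf1$ with $S\in\operatorname{End}(\Omega^2)$. The vector $\mathsf C^*\eta$ has only odd levels. By (4.6) and Step 1, $\langle\xi,U_\varepsilon\mathsf C^*\eta\rangle=0$. By Step 2, every such $\eta$ is orthogonal to
$$\mathsf Ck\mathsf L\mathbf1=(1\otimes k)(1-\sigma)\mathsf L^2\mathbf1.$$
This vector is itself of that form, so it vanishes. Its level two kernel is $(1\otimes k)(1-\sigma)(1+\sigma)$, and $k$ is invertible. ∎

*Proof of Theorem B.* Since $\sigma^2=1$, the block permutations of tensor powers of $\Omega$ are natural in both variables. They define a unitary symmetry on $\mathcal C$, with trivial twist because $g\sigma=g$. By the Doplicher–Roberts theorem [DR], $\mathcal C$ is equivalent, as a symmetric $C^*$-tensor category, to the representation category of a compact group. The generator $\Omega$ becomes a faithful real representation of dimension $d$. The remaining assertions are in Proposition 2.3. ∎

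## 5. The frame bundle

### 5.1 Construction and growth

A half-braiding on a representation $U$ of a compact group is an equivariant action on $U$ of the algebra of representative functions. The symmetry corresponds to the action by the counit. By Proposition 3.3, conjugates of the half-braiding $\psi$ of $\partial$ converge to the symmetry. Hence, for $\psi$, the augmentation ideal acts by commuting nilpotent operators.

It follows that $\Omega$ has an irreducible quotient $q:\Omega\to\Omega_0$ on which $\psi$ induces the symmetry. Let $U_0$ be the corresponding representation. From now on, $H$ denotes the image of the group in the unitary group of $U_0$, and $\mathfrak h$ its Lie algebra.

We have a fully faithful unitary tensor functor $U\mapsto E_U$ from $\operatorname{Rep}H$ to $\mathcal C$. By [N], such a functor is the spectral functor of a free action of $H$ on a $*$-algebra $P$:
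$$P=\bigoplus_{\pi\in\hat H}\bar\pi\otimes E_\pi,\qquad P^H=A,\qquad E_U=(U\otimes P)^H.$$
The structure maps are equivariant, so $G$ acts on $P$ and commutes with $H$. Extend $\tau$ by the expectation $\mathbb E:P\to A$. The extension is a trace, because the standard dualities of $\mathcal C$ are given by the two inner products, and these induce the same scalar product.

Put $R=P^G$, an ergodic $H$-algebra. Full faithfulness gives
$$A'\cap R=\mathbb C.\tag{5.1}$$
In particular, no nonzero element of $\mathfrak h_{\mathbb C}$ acts on $P$ as $[r,\cdot]$ with $r\in R$.

**Lemma 5.1.** *$P$ is finitely generated, and the span of the words of length at most $n$ has polynomially bounded dimension.*

*Proof.* Let $U=U_0\oplus\bar U_0$ and let $(\xi_j)$ be a left frame of $E_U$. The entries of the $\xi_j$ generate $P$ together with $A$. By Lemma 2.1, $\xi_jF_n\subseteq\sum_lF_{n+c}\,\xi_l$. So $\mathbb E$ sends a word of length $n$ into the span of the elements
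$$a\,S(\xi_{j_1}\otimes\dots\otimes\xi_{j_k}),\qquad a\in F_{cn},\quad k\le n,\quad S\in\operatorname{Hom}_H(U^{\otimes k},\mathbb C).$$
By Hilbert's finiteness theorem and Weyl's polarization theorem, these $S$ are spanned by permutations of tensor products of finitely many fixed invariants. Each of those is a composition of $O(k^2)$ maps $1\otimes S_0\otimes1$, with $S_0$ in a fixed finite set. Each such map raises the filtration degree of the coefficients by $O(k)$. Hence $\mathbb E$ sends words of length $n$ into $F_{Cn^3}$.

Let $W_\pi$ be the $\pi$-component of the span of words of length at most $n$. Only $\pi\subseteq U^{\otimes k}$ with $k\le n$ occur. The $\pi$-component of $P$ has a left frame $(\eta_l)$ made of combinations of words of length $k$, with $\sum\|\eta_l\|^2=(\dim\pi)^2$. Summing over orthonormal bases $w$ of $W_\pi$ and $b$ of $F_{Cn^3}$,
$$\dim W_\pi=\sum_{w,l}\|\mathbb E(w\eta_l^*)\|^2=\sum_{w,l,b}|\langle b\eta_l,w\rangle|^2\le m_{Cn^3}(\dim\pi)^2.$$
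The sum over these $\pi$ is polynomially bounded, by Weyl's dimension formula. ∎

### 5.2 Lifting the derivation

**Proposition 5.2.** *There is a finite dimensional $H$-stable space of $G$-equivariant $*$-derivations $X$ of $P$, all with $\tau X=0$, one of which has a restriction $A\to P$ that is not inner.*

*Proof.* Put $\mathfrak p=U_0^*$. The components of the connections $(q\otimes1)\nabla_{E_\pi}$ give $G$-equivariant operators $X$ on $P$, indexed $H$-equivariantly by $\mathfrak p$. As $\psi$ induces the symmetry on $\Omega_0$, they obey the Leibniz rule whenever one factor lies in $A$. They are not all inner on $A$, since $q\partial$ is not inner. We shall correct them to derivations.

**Step 1: the obstruction.** The defect $X(pp')-X(p)p'-pX(p')$ is a morphism $P\otimes_AP\to P$. By full faithfulness it equals $p_{(0)}p'_{(0)}\,\omega(p_{(1)},p'_{(1)})$ for a bilinear form $\omega$ on $\mathcal O(H)$. This form is a Hochschild $2$-cocycle with values in the counit module.

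Since $\mathcal O(H)$ is smooth, the Hochschild–Kostant–Rosenberg theorem identifies this cohomology with $\Lambda^2\mathfrak h_{\mathbb C}$. We may therefore add to $X$ a map $p\mapsto p_{(0)}f(p_{(1)})$ vanishing on $A$, chosen $H$-equivariantly by averaging, so that
$$X(pp')=X(p)p'+pX(p')+\sum r_X^{jk}\,Y_j(p)Y_k(p').\tag{5.2}$$
Here $(Y_j)$ is an orthonormal basis of $\mathfrak h$, and $X\mapsto r_X\in\Lambda^2\mathfrak h_{\mathbb C}$ is equivariant. We also adjoin the operators $p\mapsto X(p^*)^*$, indexed by $\bar{\mathfrak p}$. They satisfy (5.2) with $-\bar r_X$.

The functional $\tau X$ is $G$-invariant and $H$-finite, so it equals $\tau(z\,\cdot)$ for some $z\in R$. Apply $\tau$ to (5.2) and antisymmetrize. This shows that $\sum r_X^{jk}[Y_j,Y_k]$ acts as a multiple of $[z,\cdot]$. By (5.1),
$$\sum r_X^{jk}[Y_j,Y_k]=0.\tag{5.3}$$

**Step 2: a graded Lie algebra.** Let $\mathcal U$ be the enveloping algebra of the semidirect product of $\mathfrak h_{\mathbb C}$ with the free Lie algebra on $\mathfrak p\oplus\bar{\mathfrak p}$. Make it a Hopf algebra with $\mathfrak h$ primitive and $\Delta X=X\otimes1+1\otimes X+r_X$. Then $P$ is a $\mathcal U$-module algebra.

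Filter $\mathcal U$ by giving $\mathfrak h$ weight $1$ and a bracket of $m$ letters $X$ weight $m+1$. Then $[\mathcal U_i,\mathcal U_j]\subseteq\mathcal U_{i+j-1}$, and $\Delta$ respects the filtration. So $\operatorname{gr}\mathcal U$ is a commutative graded Hopf algebra. The iterated coproduct gives a Hopf algebra map $s$ from $\operatorname{gr}\mathcal U$ to the shuffle algebra on $\mathfrak h_{\mathbb C}$. Let $\mathcal S$ be its image. By the Milnor–Moore theorem, the graded dual of $\mathcal S$ is the enveloping algebra of a graded Lie algebra $\mathfrak n$. Here $\mathfrak n_1=\mathfrak h_{\mathbb C}^*$, and $\mathfrak n_2^*$ contains all the $r_X$.

**Step 3: $\mathfrak n$ is finite dimensional.** For $Z=\sum a\otimes b\in(P\otimes P)^G$ and $u\in\mathcal U$, put $Z(u)=\sum u(a)b\in R$. Multiply such tensors as in $P\otimes P^{op}$. Then
$$(ZZ')(u)=\sum u_{(1)}(a)\,Z'(u_{(2)})\,b.\tag{5.4}$$

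There are tensors $\omega_j$ with $\sum ab=\sum ba=0$ and $\tau(\omega_j(Y_l))=\delta_{jl}$. Otherwise, for some $Y\ne0$, the functional $Z\mapsto\tau(Z(Y))$ would factor through $(\sum ab,\sum ba)\in R\oplus R$. It would do so by an $H$-finite functional, which gives $Y(a)=ra+ar'$ with $r,r'\in R$. Taking $a=1$ shows that $Y$ is inner, contrary to (5.1).

For each multi-index $I$ of length $k$ we construct a tensor $Z_I$ such that, for all $u\in\mathcal U_k$, $Z_I(u)$ is the scalar $I$-th coefficient of $s(u)$. Start with $Z_\emptyset=1\otimes1$. By (5.4), $\omega_jZ_I$ vanishes on $\mathcal U_k$, and on $\mathcal U_{k+1}$ its trace is the $jI$-th coefficient of $s$.

The values of $\omega_jZ_I$ on $\mathcal U_{k+1}$ have $H$-types occurring in tensor powers of order $O(k)$ of a fixed representation. The corresponding spectral subspaces of $R$ have total dimension polynomial in $k$. Take a $(G\times H)$-covariant step $(v_i)$ of $P$. On these subspaces $\Phi$ is self-adjoint and fixes only scalars, by (5.1). So there $\tau=f(\Phi)$, for a polynomial $f$ of degree polynomial in $k$. By (5.4), the tensor
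$$Z_{jI}=f\Big(\sum v_i\otimes v_i\Big)\,\omega_jZ_I$$
has the required property.

The $Z_I$ involve only words of length polynomial in $k$. By Lemma 5.1, $\dim\mathcal S_k$ is polynomially bounded. By the Poincaré–Birkhoff–Witt theorem, $\dim\mathfrak n<\infty$.

**Step 4: the obstruction vanishes.** Suppose not, and choose $X\in\mathfrak p\oplus\bar{\mathfrak p}$ with $r=r_X$ real and nonzero. Commutation with $X$ induces a derivation $T$ of degree one on $\operatorname{gr}\mathcal U$, with
$$\Delta T=\Big(T\otimes1+1\otimes T+\sum r^{jk}(\operatorname{ad}Y_j\otimes Y_k+Y_j\otimes\operatorname{ad}Y_k)\Big)\Delta.$$
The shuffle algebra has no primitive elements above degree one. By induction on the degree, $T$ therefore descends to $\mathcal S$. Its transpose is a map $D:\mathfrak n\to\mathfrak n$ of degree $-1$ such that
$$D[u,v]=[Du,v]+[u,Dv]+2(r_uv-r_vu),\qquad r_u=\sum r^{jk}u(Y_j)(\operatorname{ad}Y_k)^t.$$

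Let $(u_i)$ be the basis of $\mathfrak n_1$ dual to $(Y_i)$, and write $r_i=r_{u_i}$. Each $r_i$ is a derivation of $\mathfrak n$, skew-adjoint for an $H$-invariant inner product. We have $Du_i=0$, and (5.3) gives $\sum r_iu_i=0$. Taking traces on $\mathfrak n$,
$$\sum_i\operatorname{Tr}([D,\operatorname{ad}u_i]\,r_i)=-\operatorname{Tr}\Big(D\operatorname{ad}\sum_ir_iu_i\Big)=0.$$
Since $[D,\operatorname{ad}u_i]v=2(r_iv-r_vu_i)$, this says that
$$\sum_i\|r_i\|_{HS}^2=\sum_{i,j}\langle r_iu_j,r_ju_i\rangle\le\sum_i\|r_i|_{\mathfrak n_1}\|_{HS}^2.$$
So every $r_i$ vanishes on $\mathfrak n_2$. But $\mathfrak n_2^*$ contains a copy of the irreducible representation $\mathfrak p$, on which $H$ acts faithfully. Hence $r=0$, a contradiction.

Thus the operators $X$ are derivations. Now $\tau X=\tau(z\,\cdot)$ is a trace, so $z$ is a scalar by (5.1), and $z=0$ because $X(1)=0$. Taking real and imaginary parts completes the proof. ∎

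## 6. Derivation of the main result

**Proposition 6.1.** *$A$ is a Lie extension in which some element of the Lie algebra of $K$ restricts to a derivation of $A$ that is not inner.*

The proof depends on whether the centre $Z$ of $R$ is finite dimensional, and occupies the next three subsections.

### 6.1 Some preparatory results

For an irreducible representation $x$ of $G$, regard the elements of $M_x=\operatorname{Hom}_G(x,P)$ as covariant families $s=(s_\alpha)$. This is an $R$-bimodule, with inner products $\langle s,s'\rangle_R=\sum s_\alpha^*s'_\alpha$ and ${}_R\langle s,s'\rangle=\sum s_\alpha s_\alpha'^*$.

**Lemma 6.2.** *$M_x$ is finitely generated and projective on both sides. Let $(u_i)$ be a right frame. For a bimodule endomorphism $T$, the element $e(T)=\sum{}_R\langle Tu_i,u_i\rangle$ lies in $Z$, and $\|T\|^2\le C\|e(T^*T)\|$ in operator norms. The same holds with the sides exchanged.*

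*Proof.* Apply Section 1.2 to the ergodic action of $H$ on $R$. A finitely generated $H$-stable right submodule of $M_x$ has a covariant frame $(u_i)$. The matrix $(\sum_iu_{i\alpha}u_{i\beta}^*)$ is then a projection in the finite dimensional algebra of equivariant endomorphisms of $\bar x\otimes A$. A strictly larger submodule gives a strictly larger projection. So $M_x$ is finitely generated, and likewise on the left.

The functional $\tau(r\,e(T))=\operatorname{Tr}_R(rT)$ is a trace in $r$, so $e(T)$ is central. The norms given by the two inner products are both equivalent to the largest operator norm of an entry $s_\alpha$. Also $\|T\|\le C\max\|Tu_i\|$. Since $e(T^*T)=\sum{}_R\langle Tu_i,Tu_i\rangle$, the inequality follows. ∎

The next proof uses a sum rule of the kind studied in [HS].

**Lemma 6.3.** *Let a compact Lie group $H$ act ergodically on an algebra $R$ with trivial centre. Let $\mathfrak d$ be a finite dimensional $H$-stable space of trace preserving $*$-derivations of $R$, containing the image of $\mathfrak h$. Then every element of $\mathfrak d$ is an element of $\mathfrak h$ plus an inner derivation.*

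*Proof.* Write $\mathfrak h=\mathfrak h_0\oplus\mathfrak h_1$ as a sum of $H$-stable ideals, where $\mathfrak h_0$ consists of the elements which act by inner derivations. Let $\mathfrak d_1\supseteq\mathfrak h_1$ be an $H$-stable complement to the inner derivations in $\mathfrak d$. Put $k=\dim\mathfrak d_1$ and $k_1=\dim\mathfrak h_1$. We must show that $k\le k_1$.

Consider the finitely many spectral subspaces of $R$ whose types occur in $\mathfrak d_1$ or $\mathfrak d_1\otimes\mathfrak d_1$. Choose a self-adjoint covariant family $(v_i)$ in $R$ with $\sum v_i^2=1$. Take it so large that, within these subspaces, only scalars commute with all $v_i$, and no element implements a nonzero member of $\mathfrak d_1$ on all $v_i$.

Correct $\mathfrak d_1$ by inner derivations so that its members are harmonic for $(v_i)$. The form $\sum_i\tau(X(v_i)X'(v_i))$ is then positive definite and $H$-invariant. Let $X_1,\dots,X_k$ be an orthonormal basis. As in Proposition 2.3, $n^{-1}\sum_wX_a(w)^*X_b(w)\to\delta_{ab}$, and the convergence takes place in a finite dimensional space.

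Given $\varepsilon>0$, the real and imaginary parts of the $w/\sqrt n$, for large $n$, thus form a self-adjoint family $(u_i)$ with
$$\sum_iX_a(u_i)u_i=\sum_iu_iX_a(u_i)=0,\qquad1-\varepsilon\le\Big(\sum_iX_a(u_i)X_b(u_i)\Big)_{a,b}\le1+\varepsilon.$$

Let $\Delta=-\sum X_a^2$ and $z(t)=\operatorname{Tr}e^{-t\Delta}$. The operator $\Delta$ commutes with $H$. Since inner derivations are bounded, the Casimir operator of $H$ is at most $C(1+\Delta)$, and the highest weights occurring in $R$ have bounded $\mathfrak h_0$-components. The multiplicity bound and Weyl's dimension formula give $z(t)=O(t^{-k_1/2})$ as $t\to0$.

For a lower bound, note that $\sum_i[u_i,[\Delta,u_i]]=2\sum_{i,a}X_a(u_i)^2\ge2k(1-\varepsilon)$. In an eigenbasis $(e_\alpha)$ of $\Delta$,
$$\operatorname{Tr}\big(e^{-t\Delta}[u,[\Delta,u]]\big)=\sum_{\alpha,\beta}(\lambda_\beta-\lambda_\alpha)(e^{-t\lambda_\alpha}-e^{-t\lambda_\beta})|u_{\alpha\beta}|^2\le t\sum_\alpha e^{-t\lambda_\alpha}\|[\Delta,u]e_\alpha\|^2.$$
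From $[\Delta,u]=-2\sum X_a(u)X_a+\Delta(u)$ we get $\sum_i\|[\Delta,u_i]e_\alpha\|^2\le4(1+2\varepsilon)\lambda_\alpha+C$. Therefore
$$2k(1-\varepsilon)z(t)\le-4(1+2\varepsilon)\,t\,z'(t)+Ct\,z(t).$$
Integrating gives $z(t)\ge c\,t^{-k(1-\varepsilon)/(2+4\varepsilon)}$ for $t\le1$. Since $\varepsilon$ is arbitrary, $k\le k_1$. ∎

Fix a finite set of representations $x$, closed under conjugation, whose spectral subspaces generate $P$. Let $M$ be the sum of the corresponding $M_x$.

### 6.2 The case of finite dimensional centre

By Lemma 6.2, the bimodule endomorphisms of each $M_x$ form a $C^*$-normed algebra whose norm is equivalent to a Hilbert norm. So they form a finite dimensional algebra. The $G$-equivariant $*$-automorphisms of $P$ which fix $R$ pointwise therefore form a compact Lie group $K'$, embedded in the unitary bimodule maps of $M$. This group is normalized by $H$. Put $K=K'\rtimes H$.

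Take $X$ from Proposition 5.2, not inner on $A$, and a minimal projection $p\in Z$. Apply Lemma 6.3 to $Rp$ and the stabilizer of $p$ in $H$. After subtracting from $X$ an element of $\mathfrak h$ and an inner derivation, we may assume that $X$ vanishes on $Rp$.

Suppose $pM_xp'\ne0$ for another minimal projection $p'\in Z$, and let $(u_i)$ be a left frame of this bimodule. On it $X$ is left linear. Expanding $u_ib$ in the frame gives, for $b\in Rp'$,
$$\Big(\sum\langle u_i,u_i\rangle_R\Big)X(b)=\Big[b,\ \sum\langle u_i,Xu_i\rangle_R\Big].$$
The first factor is a nonzero scalar multiple of $p'$, so $X$ is inner on $Rp'$. By (5.1), any two minimal projections of $Z$ are linked by a chain of such bimodules.

After further inner corrections, $X$ therefore vanishes on $R$. It then acts on each $M_x$ as a bimodule map, so it exponentiates into $K'$. It is still not inner on $A$. This proves Proposition 6.1 in this case.

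### 6.3 The case of infinite dimensional centre

Now $Z$ is the algebra of $H$-finite functions on a space $\mathbb X=H/L$ of positive dimension. Let $\mathbb Y\subseteq\mathbb X\times\mathbb X$ be the support of the joint left and right action of $C(\mathbb X)$ on the completion of $M$. This set is symmetric and $H$-invariant.

Suppose $(p,p')\in\mathbb Y$ and $f(p')=1$. Apply Lemma 6.2 to right multiplication by $f$, multiplied on the left by functions concentrating at $p$. This gives
$$e(|f|^2)(p)\ge1/C.\tag{6.1}$$
Taking functions $f$ with disjoint supports shows that $\mathbb Y$ has finite fibres. Thus $\mathbb Y=\{(hL,hsL):h\in H,\ s\in S\}$, where $S=S^{-1}=LSL$ and $S/L$ is finite. The identity component $L^0$ fixes $S/L$ pointwise, so $S$ normalizes $L^0$.

Let $\Gamma$ be the group generated by $S$. The $H$-finite functions on $H/\bar\Gamma$ commute with $P$. By (5.1), $\Gamma$ is dense in $H$. In particular $L^0$ is normal in $H$.

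We claim that the finitely generated group $\Gamma/L^0$ has polynomial growth. Take a representation of the $C^*$-completion of $P$ in which $C(\mathbb X)$ has an eigenvector. If $\xi$ is an eigenvector at $p'$ and $u$ is an entry of an element of $M$, then $u\xi$ is a sum of eigenvectors at the $\mathbb Y$-neighbours of $p'$.

Let $f$ equal $1$ at one neighbour $p$ and $0$ at the others. By homogeneity, $f$ can be taken from a fixed finite dimensional subspace of $Z$. By the mirror image of (6.1), $fu\xi\ne0$ for some entry $u$ of a fixed left frame of $M$. So words of length $2n$ in a fixed finite set produce eigenvectors at $|S^n/L|$ distinct points. The claim now follows from Lemma 5.1.

By the Tits alternative [Ti], the linear group $\Gamma/L^0$ is virtually solvable. Hence $H^0/L^0$ is a nontrivial torus. It follows that $Z$ contains a unitary $z$ on which $H^0$ acts by a nontrivial character.

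Put $P^0=P^{H^0}$. The finite group $H/H^0$ acts freely on $P^0$, with fixed algebra $A$. So $P^0$ is finitely generated and its $G$-spectral subspaces are finite dimensional. Its trace preserving $G$-equivariant $*$-automorphisms form a compact Lie group $K$, which contains $H/H^0$ and $\operatorname{Ad}z$.

The unitaries of $(P^0)^G$ implement a closed normal subgroup $K_{\rm in}$ of $K$. No positive power of $\operatorname{Ad}z$ lies in $K_{\rm in}$, since by (5.1) some $z^n$ would then belong to $P^0$. So there is $X$ in the Lie algebra of $K$ and not in that of $K_{\rm in}$.

By full faithfulness, an equivariant derivation of $P^0$ which vanishes on $A$ is given by a point derivation of $C(H/H^0)$, and so it is zero. Hence $X$ is not inner on $A$. Taking $(P^0,K,H/H^0)$ as the Lie extension completes the proof of Proposition 6.1. ∎

### 6.4 Proof of Theorem A

Take $P$, $K$, $H$ and $X$ as in Proposition 6.1, and put $B=P^K$. The subspaces $B\cap F_n$ filter $B$ by sums of its spectral subspaces. We estimate their dimensions.

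The restriction of $X$ to $A$ takes values in a finite bimodule, and its harmonic part is nonzero. Hence $\sum_w\|X(w)\|^2\ge cn$ for words of large length $n$. So some word of length $n$ has a nonzero component in a $K$-type $\pi$ with $\|\pi(X)\|\ge c\sqrt n$.

Each $K$-type occurring at length $m+1$ is contained in the tensor product of a fixed representation with a type occurring at length $m$. This changes $\|\pi(X)\|$ by a bounded amount. Therefore at least $c\sqrt n$ distinct $K$-types occur in words of length at most $n$.

The isotypic projections of $K$ commute with $H$ and with $G$, so they preserve every $F_m$. We obtain at least $c\sqrt n$ nonzero $G$-stable subspaces $W\subseteq F_{Cn}$, lying in distinct $K$-types. The spaces $W\cdot(B\cap F_n)$ lie in those same types, so they are independent.

Each of them has dimension at least $\dim(B\cap F_n)$. Indeed, let $\Pi$ be the projection onto $B\cap F_n$ and let $w$ run over an orthonormal basis of $W$. Then $(\dim W)^{-1}\sum w\Pi w^*$ is a positive contraction with range $W\cdot(B\cap F_n)$ and trace $\operatorname{Tr}\Pi$. Hence
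$$c\sqrt n\,\dim(B\cap F_n)\le m_{(C+1)n}=O(n^\nu),$$
which proves (1).

For (2), write $A$ as the increasing union of the invariant subalgebras generated by the $F_n$. Each is either finite dimensional or, by (1), a Lie extension of an algebra of degree at most $\nu-\frac12$. If $\nu<\frac12$, only the first case can occur. Induction on $\lfloor2\nu\rfloor$ gives (2).

In (3), $A$ is finitely generated. The subalgebra $B$ differs from $A$, because $X$ does not vanish on $A$. Hence $P^K=\mathbb C$. ∎

**Remark 6.4.** The theorem does not assert that $B$ is finitely generated, or that all of $K$ acts freely on $P$. The Kac hypothesis is used throughout, so the Podleś spheres of [B] are not covered. The requirement that each $F_n$ be a sum of spectral subspaces is used in Lemmas 2.1 and 3.2 and in the last proof. We do not know whether finite Gelfand–Kirillov dimension alone would suffice.
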